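# Explosion of smoothness from the unmarked multipliers of multimodal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ and $g$ be mixing real-analytic maps of an interval or of the circle whose cycles of each period have the same multipliers. We do not assume that the maps are conjugate or close, and no geometric correspondence between their cycles is given. If $f$ has a dominant non-resonant cycle in the interior, then $f$ and $g$ are analytically shift equivalent. In particular, if $f$ is unimodal with a quadratic critical point and $g$ is an interval map, then they are conjugate by a map that is an analytic diffeomorphism in the interior. Moreover, there is an open and dense set of $C^2$ expanding maps of degree two in which every analytic map is determined by its multipliers.

## 1. Introduction

A large part of one-dimensional dynamics asks which data force a conjugacy to be smooth. M. Shub and D. Sullivan [SS] proved that, for expanding maps of the circle, it is enough that corresponding cycles have equal multipliers. M. Martens and W. de Melo [MM] obtained this for S-unimodal maps without periodic or Cantor attractors, and S. Li and W. Shen [LS] continued their study. J. F. Alves, V. Pinheiro and A. A. Pinto [APP] proved that a conjugacy between multimodal maps which is $C^1$ at one nearby expanding point is smooth, up to a discrete set, on the basin of a renormalization interval. All these theorems start from a topological conjugacy, which marks the cycles of one map by those of the other.

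Less is known when only the list of multipliers is available. S. Wolpert [Wo] proved that the unmarked length spectrum determines a generic compact Riemann surface. C. McMullen [Mc] proved that, apart from the flexible Lattès maps, the multipliers determine a rational map up to finitely many choices. Z. Ji and J. Xie [JX2] proved that they determine a generic rational map. These moduli spaces have finite dimension. For expanding circle maps, K. Drach and V. Kaloshin [DK] proved a local theorem: under a sparsity assumption, a small perturbation with the same unmarked length spectrum is smoothly conjugate to the original map. We are not aware of an earlier global theorem in an infinite-dimensional space of one-dimensional maps.

In this paper we prove global theorems for real-analytic maps, with critical points allowed. The cycles whose exponent is nearly extremal form a sparse part of the spectrum, and we show that this part carries its own marking. It splits into families of cycles accumulating on homoclinic orbits, and the multipliers of one family determine an inverse branch of the map through a differential equation. This produces an analytic conjugacy near one periodic point, which then explodes to the whole interval.

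Multipliers of homoclinic families were used for rational maps by A. Eremenko and S. van Strien [ES] and by Z. Ji and J. Xie [JX1]. For the marked problem in billiards they were used by P. Bálint, J. De Simoi, V. Kaloshin and M. Leguil [BDKL, DKL]. Our control of nearly extremal cycles follows ideas from ergodic optimization [CLT, C].

The results have three limitations. Both maps must be analytic. The periods are part of the data. We also assume that one cycle dominates the others. This holds on open sets of maps, and we show that its lower version is $C^2$ dense for expanding maps of degree two, but we do not prove density in the analytic topology.

## 2. Rigidity from unmarked multipliers

Let $M$ be a compact interval or the circle, and let $f:M\to M$ be real-analytic. On an interval, this means that $f$ extends analytically to a neighborhood of $M$. A *cycle* is a periodic orbit, and its period is always the least one. A cycle $O\ni x$ of period $n$ has *multiplier* $\mu(O)=(f^n)'(x)$ and *exponent* $n^{-1}\log|\mu(O)|$. We call $y$ a *regular preimage* of $x$ if $f^n(y)=x$ and $(f^n)'(y)\neq0$ for some $n\ge0$.

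**Definition 1** (Mixing analytic maps). The class $\mathcal M$ consists of the real-analytic maps $f:M\to M$ such that

1. every open interval is mapped onto $M$ by some iterate; and
2. every interior point has infinitely many regular preimages.

This class contains the analytic expanding circle maps. For multimodal maps, it puts no restriction on the recurrence of the critical points. Each iterate has finitely many critical values, so (1) and (2) imply that the regular preimages of any interior point are dense. We also note that non-critical interior points are mapped to interior points.

**Definition 2** (Isospectral maps). Two maps are *isospectral* if some bijection between their cycles preserves periods and multipliers.

**Definition 3** (Dominant cycle). Let $\gamma$ be a cycle with period $q$, multiplier $\lambda$ and exponent $\chi>0$. The *defect* of a cycle $O$ of period $n$ is
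$$d(O)=n\chi-\log|\mu(O)|.$$
The cycle $\gamma$ is *dominant* if there is $\eta>0$ such that $d(O)\ge\eta$ for all $O\neq\gamma$. For an expanding circle map, $\gamma$ is *lower dominant* if $-d(O)\ge\eta$ for all $O\ne\gamma$.

Let $\gamma$ be a repelling cycle in the interior of $M$, and fix $p\in\gamma$. Choose an analytic coordinate $s$ on a small symmetric neighborhood $J$ of $p$ in which $p=0$ and $f^q(s)=\lambda s$.

**Definition 4** (Returns and loops). A *return* is a pair $(t,r)$ with $t\in J\setminus\{0\}$, $f^r(t)=p$ and $(f^r)'(t)\neq0$. Its *germ* is the local inverse $\psi$ of $f^r$ with $\psi(0)=t$. Two returns $(t,r)$ and $(t',r')$ are equivalent if $t'\in\lambda^{\mathbb Z}t$. An equivalence class is called a *loop*.

Thus a loop is a two-sided orbit that comes from $\gamma$, lands on $\gamma$ and avoids the critical points. The germs of equivalent returns are related by
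$$\psi_{t',r'}(s)=\lambda^a\psi_{t,r}(\lambda^bs),\qquad r'=r-q(a+b). \tag{2.1}$$
For every integer $a$ with $\lambda^at\in J$, all sufficiently negative integers $b$ occur in (2.1). Hence the *defect* and, when $\psi''(0)\ne0$, the *shape*
$$d(w)=r\chi+\log|\psi'(0)|,\qquad \vartheta(w)=\frac{\psi'(0)\psi'''(0)}{\psi''(0)^2}$$
depend only on the loop $w$.

**Definition 5** (Non-resonant cycle). The cycle $\gamma$ is *non-resonant* if

1. the defects of its loops are linearly independent over $\mathbb Q$; and
2. $\psi''(0)\neq0$ for every loop, and the shapes are not all equal.

**Theorem 1** (Unmarked rigidity). *Let $f:M\to M$ and $g:\tilde M\to\tilde M$ be isospectral maps in $\mathcal M$. Suppose that $f$ has a dominant non-resonant cycle in the interior of $M$. Then $f$ and $g$ are analytically shift equivalent. That is, there are $k\ge0$ and continuous maps $H:M\to\tilde M$ and $K:\tilde M\to M$, analytic in the interiors, such that*
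$$H\circ f=g\circ H,\qquad K\circ g=f\circ K,\qquad K\circ H=f^k,\qquad H\circ K=g^k .$$

The hypotheses on the cycle concern $f$ only. Non-resonance is generic (Proposition B.1). There are open sets of circle maps, and of full unimodal maps, with a dominant cycle (Proposition B.2).

**Corollary 2** (Unimodal maps). *In Theorem 1, suppose that $f$ is an interval map with a single critical point, which is non-degenerate, and that $g$ is an interval map. Then $f$ and $g$ are conjugate by a homeomorphism that is an analytic diffeomorphism between the interiors.*

**Corollary 3** (Prime degree). *In Theorem 1, suppose that $f$ is an expanding circle map of prime degree. Then $f$ and $g$ are conjugate by an analytic diffeomorphism.*

Theorem 1 and its corollaries are proved at the end of Section 6.

We observe that shift equivalence, a notion due to R. F. Williams [Wi], is the natural conclusion in general. For example, an analytic expanding map of degree six factors as $f=u\circ v$, where $u$ and $v$ are analytic coverings of degrees two and three. The map $v\circ u$ is isospectral to $f$. In topological coordinates, its multiplier at $3x$ is the multiplier of $f$ at $x$, whereas every conjugacy has the form $\pm x+j/5$. So the two maps are not smoothly conjugate when the multipliers of $f$ are distinct.

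In degree two, non-resonance is not needed.

**Theorem 4** (Expanding maps of degree two). *Let $f$ and $g$ be isospectral analytic expanding circle maps of degree two. If $f$ has a dominant or a lower dominant cycle, then $f$ and $g$ are conjugate by an analytic diffeomorphism. Furthermore, the $C^2$ expanding maps of degree two contain an open and dense set all of whose elements have a lower dominant cycle.*

The proof of Theorem 4 is given in Section 7.

## 3. Homoclinic families

We will attach a sequence of cycles to each loop, and recover the germ of the loop from their multipliers.

Let $(t,r)$ be a return of a loop $w$, with germ $\psi$. For small $\varepsilon$, the equation $s=\varepsilon\psi(s)$ has a unique solution near $0$. It is an analytic function $s(\varepsilon)=t\varepsilon+O(\varepsilon^2)$. Set
$$m(\varepsilon)=\varepsilon\,\psi'(s(\varepsilon)).$$
For large $n$, the map $f^{qn}$ sends $s(\lambda^{-n})$ to its image under $\psi$, and $f^r$ sends that point back. We obtain a cycle $O_n(w)$ with multiplier $1/m(\lambda^{-n})$. Its period is exactly $r+qn$, since it makes one excursion of bounded length and spends the remaining time near $\gamma$. These cycles form the *family* of $w$. They accumulate on $w$, and $d(O_n(w))\to d(w)$. In particular, $d(w)\ge\eta$ when $\gamma$ is dominant.

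**Lemma 3.1** (A family determines its germ). *Let $\psi$ and $\tilde\psi$ be analytic germs with $t=\psi(0)\ne0$ and $\tilde t=\tilde\psi(0)\ne0$. If $m(\varepsilon)=\tilde m(\varepsilon)$ along a sequence of non-zero numbers tending to $0$, then*
$$\tilde\psi(\kappa s)=\kappa\psi(s),\qquad\text{where }\kappa=\tilde t/t .$$

*Proof.* By analyticity, $m=\tilde m$. Differentiating $s=\varepsilon\psi(s)$ gives $s'=s/\varepsilon+ms'$, that is,
$$\frac{\varepsilon s'(\varepsilon)}{s(\varepsilon)}=\frac1{1-m(\varepsilon)} .$$
The function $\tilde s$ satisfies the same equation, so $\tilde s=\kappa s$. Therefore $\tilde\psi(\kappa s(\varepsilon))=\kappa s(\varepsilon)/\varepsilon=\kappa\psi(s(\varepsilon))$. ∎

Let $w_1,w_2$ be loops, with returns $(t_i,r_i)$ and germs $\psi_i$. For large $j$, the germ
$$\Psi_j(s)=\psi_1\big(\lambda^{-j}\psi_2(s)\big)$$
belongs to a return with time $r_1+qj+r_2$. We denote its loop by $w_1*_jw_2$. For large $j$ these loops are distinct. If $\psi_2''(0)\neq0$, the chain rule shows that, as $j\to\infty$,
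$$d(w_1*_jw_2)\to d(w_1)+d(w_2),\qquad \vartheta(w_1*_jw_2)\to\vartheta(w_2),$$
$$\Psi_j(0)\to t_1,\qquad \frac{\Psi_j''(0)}{\Psi_j'(0)}\to\frac{\psi_2''(0)}{\psi_2'(0)} . \tag{3.1}$$

## 4. Cycles with bounded defect

We will show that a long cycle with bounded defect consists of a bounded number of loops.

Let $\gamma$ be dominant. Transport the coordinate $s$ along $\gamma$, rescaling it at each point, to obtain a smooth metric in which $\|f'\|=e^\chi$ near $\gamma$. Then
$$\varphi=\log\|f'\|-\chi$$
vanishes on a closed neighborhood $U$ of $\gamma$. The sum of $\varphi$ along a cycle, or along a loop, is minus its defect. We take $U$ so small that every forward orbit contained in $U$ lies on $\gamma$, and every backward orbit contained in $U$ approaches $\gamma$ along the local inverse branch.

**Lemma 4.1** (Splitting into loops). *Let $\gamma$ be a dominant cycle of $f\in\mathcal M$.*

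1. *Let $O_j$ be cycles with bounded defects and periods tending to infinity. Then $\gamma$ is interior. There are loops $w_1,\dots,w_k$, with $k\ge1$, such that $d(O_j)\to\sum d(w_i)$ along a subsequence. If $k=1$, the cycles of this subsequence eventually belong to the family of $w_1$.*
2. *Let $v_j$ be distinct loops with bounded defects. There are loops $w_1,\dots,w_k$, with $k\ge2$, such that $d(v_j)\to\sum d(w_i)$ along a subsequence. If $k=2$, then along this subsequence $v_j=w_1*_{l_j}w_2$ eventually, with $l_j\to\infty$.*

*Proof.* By Lemma A.3, the cycles $O_j$ stay away from the critical points, and a bounded number of their points lie outside $U$. At least one point does. Pass to a subsequence so that the times spent outside $U$ form $k\ge1$ groups, where the time differences within each group are independent of $j$ and the gaps between consecutive groups tend to infinity.

Along a further subsequence, the orbit seen from the $i$-th group converges to a two-sided orbit $w_i$. This orbit avoids the critical points, is not $\gamma$, and lies in $U$ at all but finitely many times. So it comes from $\gamma$ and lands on $\gamma$. Its early points are interior, hence all its points are. Thus $\gamma$ is interior and $w_i$ is a loop. Since $\varphi=0$ on $U$, we get $d(O_j)\to\sum d(w_i)$.

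Choose a return $(t_i,r_i)$ of $w_i$ that covers the whole $i$-th group. If $k=1$, then $O_j$ passes near $t_1$, is near $p$ after $r_1$ steps, and stays in $U$ for $qn$ steps before it closes up. Hence it contains the fixed point of $\lambda^{-n}\psi_1$ near $0$. This proves (1).

A loop is a limit of the cycles in its family, so the bounds of Lemma A.3 also hold for the $v_j$. We group their times in the same way. The last group of $v_j$ lands exactly on $p$, and the solutions of $f^{r_k}(t)=p$ are isolated. Hence $v_j$ passes exactly through $t_k$. If $k=1$, this gives $v_j=w_1$, which is impossible for distinct loops. If $k=2$, then $v_j$ passes through $\psi_1(\lambda^{-l_j}t_2)$, so $v_j=w_1*_{l_j}w_2$. ∎

## 5. Matching the loops

We will now recover a marking from the spectrum. Let $f,g\in\mathcal M$ be isospectral, and let $\gamma$ be an interior dominant cycle of $f$. The corresponding cycle $\tilde\gamma$ of $g$ is dominant, with the same $q$ and $\lambda$.

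The map $f$ has loops, so both maps have long cycles with bounded defect. By Lemma 4.1, $\tilde\gamma$ is interior. We fix $\tilde p\in\tilde\gamma$ and a linearizing coordinate at $\tilde p$.

The defect of a loop of $g$ is a limit of defects of long cycles of $g$, hence of long cycles of $f$. By Lemma 4.1,
$$\text{the defect of every loop of } g \text{ is a non-empty sum of defects of loops of } f. \tag{5.1}$$

**Lemma 5.1** (Transfer of a loop). *Let $w$ be a loop of $f$ whose defect is not a sum of two or more defects of loops of $f$. Then $g$ has a loop $\tilde w$ with $d(\tilde w)=d(w)$ and the following property. The loops $w$ and $\tilde w$ have returns with the same time, whose germs satisfy*
$$\tilde\psi(\kappa_ws)=\kappa_w\psi(s)\qquad\text{for some }\kappa_w\neq0 .$$

*Proof.* Apply Lemma 4.1 to the cycles of $g$ that correspond to the $O_n(w)$. It gives $k$ loops of $g$ with total defect $d(w)$. By (5.1), $k=1$. So infinitely many of these cycles belong to the family of one loop $\tilde w$.

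Corresponding periods agree, so the return times of $w$ and $\tilde w$ are congruent modulo $q$. By (2.1), we may take them equal. Then $O_n(w)$ corresponds to $O_n(\tilde w)$ for infinitely many $n$. Hence $m(\lambda^{-n})=\tilde m(\lambda^{-n})$ for these $n$, and Lemma 3.1 applies. ∎

Each loop comes with its own scale $\kappa_w$. Non-resonance forces these scales to agree.

**Definition 6** (Following a return). Let $h$ be an analytic diffeomorphism from $J$ onto a neighborhood of $\tilde p$, with $h\circ f^q=g^q\circ h$ near $p$. We say that $h$ *follows* the return $(t,r)$ if, for all large $j$,
$$g^{r+qj}\circ h=h\circ f^{r+qj}\quad\text{near }t .$$

By (2.1), this property depends only on the loop.

**Lemma 5.2** (One scale for all loops). *Suppose that $\gamma$ is non-resonant. After shrinking $J$, there is $\kappa\ne0$ such that the map $h(s)=\kappa s$, written in the linearizing coordinates, follows every return of $f$.*

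*Proof.* By linear independence, Lemma 5.1 applies to every loop $w$ of $f$. Note that $\vartheta(\tilde w)=\vartheta(w)$.

We first check that $\tilde w$ is the only loop of $g$ with defect $d(w)$. The family of any such loop corresponds to long cycles of $f$ whose defects tend to $d(w)$. By Lemma 4.1 and linear independence, all but finitely many of them lie in the family of $w$. That family has one cycle for each large period in one residue class modulo $q$. Since the correspondence between cycles is injective, it cannot absorb two families of $g$.

Now let $w_1,w_2$ be loops of $f$ with different shapes. Let $\psi_i$, $\tilde\psi_i$ and $\kappa_i$ be given by Lemma 5.1, and put $v_j=w_1*_jw_2$. The loops $\tilde v_j$ are distinct, and their defects tend to $d(w_1)+d(w_2)$. By Lemma 4.1(2), a subsequence splits into $k\ge2$ loops of $g$. By (5.1) and linear independence, $k=2$, and these two loops have defects $d(w_1)$ and $d(w_2)$. So they are $\tilde w_1$ and $\tilde w_2$, in some order.

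By (3.1), $\vartheta(\tilde v_j)=\vartheta(v_j)\to\vartheta(w_2)\ne\vartheta(w_1)$. This excludes the reversed order. Hence, along a subsequence,
$$\tilde v_j=\tilde w_1*_{l_j}\tilde w_2,\qquad l_j\to\infty .$$
Lemma 5.1 for $v_j$, together with (2.1), gives numbers $\alpha_j,\beta_j$ with
$$\tilde\Psi_{l_j}(\alpha_js)=\beta_j\Psi_j(s),\qquad \alpha_j/\beta_j\in\lambda^{\mathbb Z}.$$
Evaluating at $s=0$ and using (3.1), we get $\beta_j\to\kappa_1$. Comparing the ratios of second to first derivatives at $0$, we get $\alpha_j\to\kappa_2$. The set $\lambda^{\mathbb Z}$ is closed in $\mathbb R\setminus\{0\}$, so $\kappa_2/\kappa_1\in\lambda^{\mathbb Z}$.

The shapes are not all equal. Hence two loops with the same shape can both be compared with a third loop, and all the $\kappa_w$ lie in a single class $\kappa\lambda^{\mathbb Z}$.

Finally, let $(t,r)$ be a return of $w$, and write $\kappa_w=\kappa\lambda^i$. For large $j$, the germ of $(t,r+qj)$ is $\lambda^a\psi(\lambda^bs)$, where $\psi$ is the germ in Lemma 5.1. Its conjugate by $h$ is $\lambda^{a-i}\tilde\psi(\lambda^{b+i}s)$. By (2.1), this is the germ of the return $(\kappa t,r+qj)$ of $g$. So $h$ follows $(t,r)$. ∎

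## 6. Explosion of the local conjugacy

We will extend $h$ to the whole of $M$, at the cost of composing it with an iterate of $g$.

**Lemma 6.1** (Explosion from $J$ to $M$). *Suppose that $h$ follows every return of $f$. Then there is a continuous finite-to-one map $H:M\to\tilde M$, analytic in the interior, such that $H\circ f=g\circ H$. Moreover, $H=g^k\circ h$ on $J$ for some multiple $k$ of $q$.*

*Proof.* A *chart* is a pair $(V,n)$, where $V$ is an open interval with closure in $J$ and $f^n|V$ is a diffeomorphism onto its image. It defines the analytic map
$$H_{V,n}=g^n\circ h\circ(f^n|V)^{-1}\qquad\text{on } f^n(V).$$

*Claim.* Let $H_1,H_2$ come from two charts, and let $A$ be an open interval on which both are defined. Then $g^l\circ H_1=g^l\circ H_2$ on $A$ for all large $l$.

Choose a regular preimage $x\in A$ of $p$, say $f^i(x)=p$, whose lifts $t_1,t_2$ to the two charts are non-zero. If $n_1,n_2$ are the times of the charts, then $(t_1,n_1+i)$ and $(t_2,n_2+i)$ are returns. Since $h$ follows them, for large $j$ we have
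$$g^{i+qj}\circ H_1=h\circ f^{i+qj}=g^{i+qj}\circ H_2\quad\text{near }x .$$
The claim follows by analytic continuation along $A$.

Take a compact interval $J'\subset J$ and $N$ with $f^N(J')=M$. Cutting $J'$ at finitely many points gives charts whose images cover $M$ except for a finite set. Each missing interior point has a regular preimage in $J$, so it is covered by one more chart. We also add a chart $(V,0)$ with $p\in V$.

The overlaps of these finitely many images have finitely many components. By the claim, for some multiple $k$ of $q$, the maps $g^k\circ H_{V,n}$ patch to an analytic map $H$ on the interior of $M$. Each $f^n|V$ extends to a homeomorphism of the closures. Hence $H$ extends continuously to the endpoints and is finite-to-one. It equals $g^k\circ h$ near $p$, and therefore on $J$.

Let $A$ be a component of the set of non-critical interior points of $f$. Choose a small chart $(V,n)$ with $f^n(V)\subset A$ on whose image $H=g^k\circ H_{V,n}$, and such that $(V,n+1)$ is also a chart. Then $H_{V,n+1}\circ f=g\circ H_{V,n}$. By the claim, for large $l$,
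$$g^l\circ H\circ f=g^{l+1}\circ H$$
holds on an open subset of $A$, and hence on $A$. There are finitely many components $A$, so we may replace $H$ by $g^l\circ H$ for one large multiple $l$ of $q$. ∎

**Lemma 6.2** (No extra loops). *In the setting of Lemma 6.1, the map $h^{-1}$ follows every return of $g$.*

*Proof.* Let $(\tilde t,r)$ be a return of $g$ with $\tilde t=h(t)$. For every $n$, we have $H\circ f^n=g^{n+k}\circ h$ on $J$, and the right side has non-zero derivative at $t$. By induction on $n$, the forward orbit of $t$ stays in the interior and meets no critical point of $f$ or of $H$.

This orbit eventually stays in the finite set $H^{-1}(\tilde\gamma)$, so it lands on a cycle. Along that cycle $H$ is a local diffeomorphism onto a neighborhood of $\tilde\gamma$, so the cycle has exponent $\chi$. By dominance, it is $\gamma$.

Thus $(t,n)$ is a return of $f$ for some large $n$. Since $H(p)=\tilde p$, we have $n\equiv r \pmod q$. The identity saying that $h$ follows $(t,n)$ also says that $h^{-1}$ follows $(\tilde t,r)$. ∎

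*Proof of Theorem 1.* Lemmas 5.2 and 6.1 give $H$, with $H=g^{k_1}\circ h$ near $p$. By Lemma 6.2, we may apply Lemma 6.1 to $h^{-1}$ with the roles of $f$ and $g$ exchanged. This gives $K$, with $K=f^{k_2}\circ h^{-1}$ near $\tilde p$.

Both $k_1$ and $k_2$ are multiples of $q$, so $K\circ H=f^k$ near $p$, where $k=k_1+k_2$. Both sides commute with $f$, and an iterate of $f$ maps any neighborhood of $p$ onto $M$. Hence $K\circ H=f^k$ everywhere. In the same way, $H\circ K=g^k$. ∎

*Proof of Corollary 2.* Let $c$ be the critical point of $f$. Suppose that $H$ has a turning point $x$. Then $f^k=K\circ H$ turns at $x$, so $k\ge1$ and the orbit of $x$ reaches $c$. If $x\ne c$, the identity $H\circ f=g\circ H$ shows that $H$ also turns at $f(x)$. Following the orbit, we find that $H$ turns at $c$.

Let $\iota$ be the non-trivial analytic involution about $c$ with $f\circ\iota=f$. Then $g\circ H\circ\iota=g\circ H$. Near $c$, the maps $H$ and $H\circ\iota$ take values on the same side of $H(c)$, where $g$ is locally injective. So $H\circ\iota=H$ near $c$, and by analyticity wherever $\iota$ is defined.

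Hence $H=H_1\circ f$ with $H_1$ continuous. The map $H_1$ is analytic in the interior, because every interior point has a non-critical interior preimage. Since $f$ is onto, $H_1\circ f=g\circ H_1$ and $K\circ H_1=f^{k-1}$.

Repeating this step, we reach a map $H_j$ with no turning point and with $K\circ H_j=f^{k-j}$. Its image is a non-degenerate $g$-invariant interval, so $H_j$ is a homeomorphism onto $\tilde M$.

The point $c$ is not periodic, since $f$ has no attracting cycle. So every local degree of $f^{k-j}$ is $1$ or $2$. At an interior point, the local degree of $H_j$ is odd and divides that of $f^{k-j}$. Hence it equals $1$. ∎

*Proof of Corollary 3.* Let $D$ be the degree of $f$. Since $K\circ H=f^k$ is a local diffeomorphism, $\tilde M$ is a circle and $H$ is an analytic covering. Its deck group is a subgroup of the deck group of $f^k$, which is cyclic of order $D^k$. As $D$ is prime, this subgroup is the deck group of some $f^j$. So $H=H_j\circ f^j$, where $H_j$ is an analytic diffeomorphism, and $H_j\circ f=g\circ H_j$. ∎

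## 7. Expanding maps of degree two

We will see that, in degree two, a single loop is enough.

For a lower dominant cycle of an expanding map, we change the signs of $\varphi$ and of all defects. Lemma A.3 remains true, by the remark after its proof. The proofs of Lemmas 4.1 and 5.1 are then unchanged.

*Proof of Theorem 4.* The last assertion is Proposition B.3. We prove the first in three steps.

*Step 1: the local conjugacy is affine in topological coordinates.* By Lemma 4.1(2), some loop $w$ of $f$ has minimal defect, so Lemma 5.1 applies to it. Let $h(s)=\kappa_ws$.

Choose topological coordinates in which both $f$ and $g$ are $x\mapsto2x$ on $\mathbb R/\mathbb Z$. The two original analytic structures lift to analytic structures $\mathcal S$ and $\tilde{\mathcal S}$ on $\mathbb R$. Lift $p$ and $\tilde p$ to rational numbers. The lifts of $f^q$ and $g^q$ fixing them are
$$T(x)=p+2^q(x-p),\qquad \tilde T(x)=\tilde p+2^q(x-\tilde p).$$
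Using $h\circ T=\tilde T\circ h$, we extend $h$ to an analytic diffeomorphism $\Theta:(\mathbb R,\mathcal S)\to(\mathbb R,\tilde{\mathcal S})$.

The germ $\psi$ extends to the lift $x\mapsto t+2^{-r}(x-p)$ of $f^{-r}$, where $t\neq p$ is rational. The same holds for $\tilde\psi$. By analytic continuation, $\Theta\circ\psi=\tilde\psi\circ\Theta$ on $\mathbb R$.

The commutator of $T$ and $\psi$ is the translation by a non-zero rational $a$. The commutator of $\tilde T$ and $\tilde\psi$ is the translation by a non-zero rational $\tilde a$. Conjugating by powers of $T$, we get
$$\Theta(x+2^{-qn}a)=\Theta(x)+2^{-qn}\tilde a\qquad\text{for all }n .$$
By continuity, $\Theta(x)=\theta(x+c)$, with $\theta$ and $c$ rational.

*Step 2: removing the translation.* Let $G$ be the group of rational numbers $a$ for which $x\mapsto x+a$ is an analytic diffeomorphism of $\mathcal S$. Define $\tilde G$ in the same way for $\tilde{\mathcal S}$. Both groups contain $\mathbb Z$ and are invariant under multiplication by $2$ and by $1/2$. Also $\tilde G=\theta G$.

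The map $x\mapsto\Theta^{-1}(2\Theta(x))=2x+c$ is an analytic diffeomorphism of $\mathcal S$, so $c\in G$. Hence $x\mapsto\theta x$ is an analytic diffeomorphism from $\mathcal S$ to $\tilde{\mathcal S}$.

*Step 3: computing $\theta$.* Suppose that $1/u\in G$, with $u$ odd. The rotation by $1/u$ is then analytic and commutes with an iterate of $f$. So it sends periodic points to periodic points with the same exponent. By dominance it preserves $\gamma$, and therefore $u$ divides $q$.

It follows that $G=u^{-1}\mathbb Z[1/2]$ for a maximal such $u$. Likewise $\tilde G=\tilde u^{-1}\mathbb Z[1/2]$. Thus $\theta=\pm2^ju/\tilde u$ for some $j\in\mathbb Z$, and $x\mapsto\pm(u/\tilde u)x$ is also an analytic diffeomorphism from $\mathcal S$ to $\tilde{\mathcal S}$. It conjugates the maps induced by $f$ on $\mathbb R/u^{-1}\mathbb Z$ and by $g$ on $\mathbb R/\tilde u^{-1}\mathbb Z$.

Every cycle of the first quotient lifts to cycles of $f$ with the same exponent. So this quotient has exactly one cycle with exponent $\chi$, namely the image of $\gamma$, and its period is $q/u$. For the second quotient, the period is $q/\tilde u$. Hence $u=\tilde u$, and $x\mapsto\pm x$ is an analytic conjugacy between $f$ and $g$. ∎

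## Appendix A. Properties of maps with a dominant cycle

We use the metric of Section 4, and write $S_n\phi(x)=\sum_{i<n}\phi(f^ix)$. Let
$$\chi_*=\lim_{n\to\infty}\frac1n\log\max_M\|(f^n)'\|\ \ge\ \chi>0,\qquad \varphi_*=\log\|f'\|-\chi_* .$$

**Lemma A.1** (Closing). *For every $C\ge0$ there are $n_0$, $\delta_0$ and $L$ with the following property. Let $x_0,\dots,x_n$ be an orbit segment in $M$, with $n\ge n_0$ and $\operatorname{dist}(x_0,x_n)\le\delta\le\delta_0$. Suppose that $S_j\varphi_*(x_{n-j})\ge-C$ for $0\le j\le n$. Then there is $y\in M$ with*
$$f^n(y)=y,\qquad \operatorname{dist}(y,x_n)\le2\delta,\qquad |S_n\varphi_*(y)-S_n\varphi_*(x_0)|\le L\delta .$$

*Proof.* By the definition of $\chi_*$, there is $C_1$ with $S_j\varphi_*\le C_1+j\chi_*/2$ on $M$ for all $j$. Writing $\varphi_*(x_{n-j})$ as a difference of two tail sums, we get, for some $C_2=C_2(C)$,
$$\|(f^j)'(x_{n-j})\|\ge e^{j\chi_*-C},\qquad \|f'(x_{n-j})\|\ge e^{-j\chi_*/2-C_2}.$$

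Pull back the ball of radius $\rho$ about $x_n$ along the segment, using the extension of $f$ if necessary. Suppose that the total distortion of the earlier steps is at most $2$. Then the interval at step $j$ has length $O(\rho e^{-j\chi_*})$. Since $f''$ is bounded, $\log\|f'\|$ varies on it by $O(\rho e^{-j\chi_*/2})$. These errors are summable, so the induction closes for all $\rho$ smaller than a constant depending on $C$.

We obtain an inverse branch of $f^n$ whose log-derivative varies by $O(\rho)$. For $n\ge n_0$ it contracts by a factor $1/2$. Taking $\rho=2\delta$, it maps the ball into itself, and its fixed point $y$ satisfies the estimates.

Suppose that $y\notin M$. Since $M$ is invariant, the whole orbit of $y$ lies outside $M$. So there is an endpoint $e_i$ of $M$ between $f^i(y)$ and $x_i$. The point $f(e_i)$ belongs to the finite set $f(\partial M)$ and lies within $O(\delta)$ of $e_{i+1}$. For small $\delta_0$, this gives $f(e_i)=e_{i+1}$. Then $e_0$ is a second fixed point of the contraction, which is absurd. ∎

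**Lemma A.2** (Bounded sums). *We have $\chi_*=\chi$, and there is $C_0$ such that $S_n\varphi\le C_0$ on $M$ for all $n$.*

*Proof.* Suppose that the sums of $\varphi_*$ are unbounded above. Put $\Phi=1+\max(0,\sup\varphi_*)$. Along a segment with a very large sum, mark the first times at which the partial sums exceed $\Phi,2\Phi,3\Phi,\dots$ Between two marked times, all tail sums are non-negative and the total is at least $1$.

If there are enough marked times, two of them are at least $n_0$ apart and give $\delta$-close points, where $L\delta<1$. Lemma A.1 then yields a cycle with exponent larger than $\chi_*\ge\chi$. This contradicts dominance. So $S_n\varphi_*\le C_0$ for some $C_0$.

By subadditivity, for each $n$ there is $x$ with $S_n\varphi_*(x)\ge0$. Every subsegment of this segment has sum at least $-2C_0$. Given $l\ge n_0$, take $n$ so large that two of the times divisible by $l$ give $\delta$-close points. Lemma A.1 yields a cycle with exponent at least $\chi_*-(2C_0+1)/l$. Hence $\chi\ge\chi_*$, and $\varphi_*=\varphi$. ∎

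**Lemma A.3** (Few points away from $\gamma$). *For every $C$ and every neighborhood $U$ of $\gamma$, there is $N$ such that a cycle with defect at most $C$ has at most $N$ points outside $U$. Furthermore, $\varphi\ge-C-C_0$ on such a cycle.*

*Proof.* Apply Lemma A.2 to the complement of a segment of the cycle. It shows that every segment no longer than the period has sum at least $-C-C_0$. This gives the second assertion, and allows us to use Lemma A.1 with the constant $C+C_0$.

Fix $\delta\le\delta_0$ with $L\delta<\eta/2$ and $2\delta<\operatorname{dist}(\gamma,M\setminus U)$. Suppose that the cycle has many points outside $U$. Then we can select $k>2C/\eta$ of them that are mutually $\delta$-close and at least $n_0$ apart in time.

These points cut the cycle into $k$ segments. By Lemma A.1, each segment closes to a periodic orbit different from $\gamma$. By dominance, each segment has sum at most $-\eta/2$. The total is less than $-C$, which is a contradiction. ∎

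We observe that the same proofs apply to a lower dominant cycle of an expanding map, with $-\varphi$ in place of both $\varphi$ and $\varphi_*$. In that case the conclusion of Lemma A.1 holds without any condition on tail sums, by uniform expansion. The first part of the proof of Lemma A.2 then bounds the sums, and the proof of Lemma A.3 is unchanged.

## Appendix B. Abundance of the hypotheses

Let $E\subset M$ be a finite set, possibly empty. Fix a small complex neighborhood of $M$. Let $\mathcal B_E$ be the Banach space of bounded holomorphic functions on it that are real on $M$ and vanish on $E$ together with their first derivative.

**Proposition B.1** (Non-resonance is generic). *Let $\gamma$ be an interior repelling cycle of $f\in\mathcal M$. For a residual set of small $v\in\mathcal B_E$, the continuation of $\gamma$ is non-resonant for $f+v$.*

*Proof.* Each loop persists under $C^4$-small perturbations. Its $3$-jet varies continuously, and analytically along lines in $\mathcal B_E$. There are countably many continuations of loops and countably many relations to avoid. So it suffices to destroy one relation, among finitely many loops, by an arbitrarily small perturbation.

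Choose a loop $w$ occurring in the relation. Take a point $x\notin E$ of its backward tail, so close to $\gamma$ that the other loops in the relation miss it. A smooth perturbation supported near $x$ and vanishing at $x$ leaves all these orbits in place. Its first derivative at $x$ changes $d(w)$ and no other defect. When that derivative is zero, its second and third derivatives change $\psi''(0)$ and $\psi'''(0)$ freely, for $w$ only. So some $C^4$-small smooth perturbation destroys the relation.

Approximate this perturbation in $C^4$ by a polynomial $v_1\in\mathcal B_E$, trigonometric in the case of the circle. The relation still fails for $v_1$. By analyticity in $\varepsilon$, it fails for $\varepsilon v_1$ with $\varepsilon$ arbitrarily small. ∎

**Proposition B.2** (Open sets with a dominant cycle). *Let $f$ be $C^2$. Suppose that $|f'|$ attains its maximum exactly on a cycle $\gamma$, and that this maximum exceeds $1$. Then the continuation of $\gamma$ is dominant for every map that is $C^2$-close to $f$.*

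*Proof.* Use the standard metric and fix a small neighborhood $U$ of $\gamma$. For $f$, we have $\varphi\le0$ everywhere and $\varphi\le-3\eta$ outside $U$, for some $\eta>0$. For a nearby map, $\varphi\le-2\eta$ outside $U$.

During one passage through $U$, the distances to the continued cycle grow geometrically. The derivative of $\varphi$ is uniformly close to the old one on $U$, and $\varphi$ has zero sum along the continued cycle. So each passage contributes at most $\eta$ if the map is close enough to $f$. Every passage is followed by a point outside $U$. Hence every other cycle has defect at least $\eta$. ∎

For a unimodal example, take an odd expanding map $F$ of degree two on $\mathbb R/2\pi\mathbb Z$. Choose it so that $F'$ attains its maximum exactly on the cycle of period two, and so that $F'(0)^2<\max F'$. By Proposition B.2, every nearby odd analytic map $F_1$ has a dominant cycle.

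The formula $f(\cos x)=\cos F_1(x)$ defines a full unimodal map $f\in\mathcal M$, with a quadratic critical point. Its fixed endpoint has multiplier $F_1'(0)^2$, and its other cycles have the exponents of their lifts. So its interior fixed point is dominant. Let $E$ be the critical orbit of $f$. All maps near $f$ in $f+\mathcal B_E$ arise in the same way, and by Proposition B.1 a generic one satisfies the hypotheses of Corollary 2.

Our last proposition uses a theorem of W. Huang, L. Xu and D. Yang [HXY]: *there is an open and dense set of $C^2$ expanding circle maps whose Lyapunov minimizing measure is unique and supported on a cycle.*

**Proposition B.3** (Density of lower dominance). *The $C^2$ expanding maps of degree two contain an open and dense set all of whose elements have a lower dominant cycle.*

*Proof.* Label the cycles by conjugating each map to the doubling map. Let $\mathcal V_\gamma$ be the closed set of maps for which the cycle $\gamma$ has minimal exponent. By [HXY] and Baire's theorem, the union of the interiors of the $\mathcal V_\gamma$ is dense. We show that $\gamma$ is lower dominant for every $f$ in the interior of $\mathcal V_\gamma$. Here the defect is $d(O)=\log\mu(O)-n\chi$, and $C$ denotes constants depending only on $f$.

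Let $Z$ be the $\rho$-neighborhood of $\gamma$. Choose a $C^2$ function $v$ supported in $Z$ such that, on $Z$,
$$|v(x)|\le C\operatorname{dist}(x,\gamma),\qquad |v'(x)-f'(x)|\le C\rho^{-1}\operatorname{dist}(x,\gamma).$$
For fixed $\rho$ and small $\varepsilon>0$, the map $f+\varepsilon v$ belongs to $\mathcal V_\gamma$. Its cycle $\gamma$ has exponent $\chi+\log(1+\varepsilon)$.

Let $O\ne\gamma$ be a cycle of period $n$, and let $O_\varepsilon$ be its continuation. Suppose that $O_\varepsilon$ makes $P$ passages through $Z$ and has $n'\ge1$ points outside $Z$. Along each passage, the distances to $\gamma$ add up to at most $C\rho$. Two estimates follow.

- The change from $f'$ to $f'+\varepsilon v'$ raises the sum of log-derivatives along $O_\varepsilon$ by at most $(n-n')\log(1+\varepsilon)+C\varepsilon P$.
- By expansion, the distances between corresponding points of $O$ and $O_\varepsilon$ add up to at most $C\varepsilon\sum_{O_\varepsilon}|v|\le C\varepsilon\rho P$.

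Since $\log f'$ is Lipschitz, we obtain
$$0\le d(O_\varepsilon)\le d(O)-n'\log(1+\varepsilon)+C\varepsilon P .$$
After each passage, the orbit stays outside $Z$ for at least $C^{-1}\log(1/\rho)$ steps. So, if $\rho$ is small, the last term is at most $\tfrac12n'\log(1+\varepsilon)$. Therefore $d(O)\ge\tfrac12\log(1+\varepsilon)$ for every $O\neq\gamma$. ∎
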